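\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\Ofl}{\mathcal O^{\flat+}}
\newcommand{\oo}{\mathfrak o}
\newcommand{\m}{\mathfrak m}
\newcommand{\tp}{\tilde p}
\newcommand{\Sdet}{S\langle\det\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{The higher chromatic image of J and the vanishing conjecture}
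\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute, in a range of degrees, the homotopy of the $K(n)$-local sphere indexed by powers of the determinant sphere. For $p>n+1$, we show that Westerland's higher image of $J$ is the entire group in which it lies when $(n-1)^2<2p-2$, and that this bound is sharp. The main input is a proof of the chromatic vanishing conjecture for all $p>n$, together with a computation of the mod $p$ cohomology of the Morava stabiliser group in the weight of $v_1$. As an application, the exotic Picard group vanishes in a new range, which includes height $3$ at the prime $5$.
\end{abstract}

\section{Introduction}

Fix an odd prime $p$, and let $\ell$ be a nonzero integer of $p$-adic valuation $k$. In $K(1)$-local terms, Adams' calculation of the image of $J$ says that
$$[S^{2\ell(p-1)},L_{K(1)}S^1]\cong\Z/p^{k+1}.$$
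Westerland \cite{W} found a version of this at every height, in which the determinant sphere $\Sdet$ replaces $S^2$. Write $S^j$ for the $K(n)$-local $j$-sphere, and $S=S^0$. His main theorem is that $[\Sdet^{\otimes\ell(p-1)},S^1]$ contains a copy of $\Z/p^{k+1}$, and that for $n^2<2p-3$ the quotient is the $p^{k+1}$-torsion subgroup of $\pi_{-1}S$. This leaves open when the cyclic subgroup is everything, and what happens for other target spheres.

Define integers $b_s$ and $c_s$ by
$$\sum_s b_st^s=\prod_{i=2}^{n}(1+t^{2i-1}),\qquad \sum_s c_st^s=\prod_{i=1}^{n-1}(1+t^{2i-1}).$$

\begin{thm}\label{main}
Let $n\ge2$ and $p>n+1$.
\begin{enumerate}
\item If $(n-1)^2<2p-2$, then for $1\le j\le 2p-1$,
$$[\Sdet^{\otimes\ell(p-1)},S^j]\cong(\Z/p^{k+1})^{b_{j-1}}.$$
In particular, $[\Sdet^{\otimes\ell(p-1)},S^1]\cong\Z/p^{k+1}$.
\item If $n^2\le4p-4$, then $[\Sdet^{\otimes\ell(p-1)},S^1]\cong\Z/p^{k+1}\oplus Q$, where $Q$ is a finite $p$-group with exactly $c_{2p-2}$ cyclic summands. The group $Q$ is nonzero precisely when $(n-1)^2\ge2p-2$.
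\end{enumerate}
\end{thm}

This is proved in section \ref{top}. For example, if $n=3$, $p\ge5$ and $1\le j\le9$, the group is $\Z/p^{k+1}$ for $j=1,4,6,9$ and zero otherwise. At $(n,p)=(6,11)$, the group for $j=1$ has two cyclic summands. The subgroup $\Z/p^{k+1}$ is in fact a direct summand at every height and odd prime (Proposition \ref{summand}).

The extra classes persist at larger heights. To prove this we use the homotopy classes constructed in the recent preprint \cite{O2}. The next theorem is the only result below that depends on that preprint.

\begin{thm}\label{iff}
Let $n\ge2$ and $p>n+1$. Then $[\Sdet^{\otimes\ell(p-1)},S^1]\cong\Z/p^{k+1}$ if and only if $(n-1)^2<2p-2$.
\end{thm}

\subsection{The vanishing conjecture}

Let $E_*$ be the coefficients of Morava $E$-theory of height $n$ over $\F_{p^n}$, and let $\G_n=\mathbb S_n\rtimes\Gal(\F_{p^n}/\F_p)$ be the stabiliser group. The \emph{vanishing conjecture} of Beaudry-Goerss-Henn \cite{BGH} predicts that the constants account for all of $H^*(\G_n,E_0)$. It is known for $n\le2$. At every height, Barthel-Schlank-Stapleton-Weinstein \cite{BSSW} proved it up to bounded $p$-power torsion. We remove the torsion when $p>n$.

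\begin{thm}\label{vanish}
Let $p>n\ge2$. For every continuous character $\chi:\G_n\to1+p\Z_p$, including the trivial one, the map
$$H^*(\G_n,W(\F_{p^n})(\chi))\to H^*(\G_n,E_0(\chi))$$
is an isomorphism. Furthermore, $H^s(\G_n,E_0/p)\cong H^s(\GL_n(\Z_p),\F_p)$ for all $s$.
\end{thm}

The bound in Theorem \ref{main} comes from the next row of the descent spectral sequence.

\begin{thm}\label{weight}
If $n\ge2$ and $p>n+1$, then $H^s(\G_n,E_{2p-2}/p)\cong H^s(\Z_p^\times\times\GL_{n-1}(\Z_p),\F_p)$ for all $s$. This group has dimension $c_s+c_{s-1}$.
\end{thm}

\subsection{The exotic Picard group}

Let $\kappa_n$ be the group of invertible $K(n)$-local spectra with the Morava module of the sphere. For $p>n+1$, it vanishes by sparseness if $n^2<2p-1$ \cite{HMS}. Culver-Zhang \cite{CZ} studied the boundary case $n^2=2p-1$, which includes $(n,p)=(3,5)$.

\begin{cor}\label{pic}
If $n\ge2$, $p>n+1$ and $(n-1)^2<2p-2$, then $\kappa_n=0$, and $\pi_{-j}S\cong\Z_p^{b_j+b_{j-1}}$ for $1\le j\le2p-1$.
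\end{cor}

\subsection{The method, and earlier work}

The idea of passing from the Lubin-Tate tower to the Drinfeld tower is that of \cite{BSSW}. The comparison made there loses a power of $p$. We compare mod $p$ prismatic cohomology instead. This is a module over a power series ring $\F[[z]]$, and Frobenius bounds its torsion by $z^{(n-1)/(p-1)}$. For $p>n$ the exponent is less than one, which forces the torsion to vanish. The Hodge numbers can then be read off from the Galois action on the \'etale cohomology of Drinfeld space.

These steps adapt ideas from the smooth proper case: Fontaine-Laffaille theory \cite{FL}, the torsion bounds of Caruso and Min \cite{Car,Min}, and the Sen operator of Bhatt-Lurie \cite{BL}. The geometry of section \ref{drinfeld} follows Schneider-Stuhler \cite{SS}.

Cohomology with trivial coefficients was computed by Kang-Salch \cite{KS} for $p\gg n$ and by Dotto-Le Hung \cite{DLH} for $p>n+1$. We use the latter result. The recent papers \cite{BMR,O2} study the localisations of $S$ at lower heights, and \cite{O1} proves that its homotopy groups are finitely generated. We do not assume any such finiteness.

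\section{Generalities on the Lubin-Tate stack}

From now on $n\ge2$ and $d=n-1$. Group cohomology is continuous. Quotients and tensor products of complexes are derived, and $C(-,-)$ denotes continuous functions.

\subsection{The Lubin-Tate ring}\label{LT}

Let $\F=\overline\F_p$, $W=W(\F)$ and $G=\mathbb S_n$. Let $A\cong W[[u_1,\dots,u_d]]$ be the deformation ring of the Honda formal group over $\F$, and let $\m$ be the maximal ideal of $\bar A=A/p$. Write $\mathcal G$ for the universal $p$-divisible group, $\mathcal G^D$ for its dual and $\omega$ for its cotangent line. Write $\Omega^i$ for the continuous $i$-forms on $A$ over $W$. The Kodaira-Spencer map is a $G$-equivariant isomorphism
\begin{equation}\label{KS}
\Omega^1\cong\omega\otimes(\Lie\mathcal G^D)^*.
\end{equation}

If $H^s(G,\omega^i/p)$ has finite dimension over $\F$, then $H^s(\G_n,E_{2i}/p)$ has the same dimension over $\F_p$. Indeed, modulo powers of $\m$ the two differ by Galois descent and extension of scalars, and one passes to the limit.

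\subsection{The two towers}

Let $\mathcal M$ be the generic fibre of $\operatorname{Spf}A$. Let $\HH\subset\PP^d$ be Drinfeld space, the complement of the $\Q_p$-rational hyperplanes, and put $\Gamma=\GL_n(\Z_p)$. By Faltings and Scholze-Weinstein (\cite{SW}; see \cite[Theorem 3.9.1]{BSSW}), there is an isomorphism of v-stacks over $W[1/p]$,
$$Y:=[\mathcal M/G]\cong[\HH/\Gamma].$$
After possibly twisting the action of $\Gamma$ by the inverse transpose, the linear dual of the local system $\mathcal G[p]$ corresponds to the standard representation $\F_p^n$.

We base change all of these spaces to $C=\mathbb C_p$ and use v-cohomology. It carries an action of the absolute Galois group $\Gal$ of $W[1/p]$. Colmez-Dospinescu-Nizio\l\ \cite[Theorem 1.1]{CDN} give $\Gamma\times\Gal$-equivariant topological isomorphisms
\begin{equation}\label{CDN}
H^i(\HH,\F_p)\cong \mathrm{Sp}_i^*(-i),\qquad 0\le i\le d,
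\end{equation}
and vanishing for $i>d$. Here $\mathrm{Sp}_i$ is a generalised Steinberg representation over $\F_p$. We need only that $\mathrm{Sp}_0=\F_p$ and that each $\mathrm{Sp}_i$ is admissible, so that its dual is finitely generated over $\F_p[[\Gamma]]$.

\subsection{Two prisms}

Let $\Z_p^\times$ act on $W[[q-1]]$ by $q\mapsto q^a$, and let $\varphi(q)=q^p$. The ring of $\mu_{p-1}$-invariants is $\Lambda=W[[\tp]]$, where $\tp=1+\sum_{a\in\mu_{p-1}}q^a$. This element is a unit multiple of $(q^p-1)/(q-1)$, and $I=(\tp)$ makes $\Lambda$ a prism \cite[\S3.8]{BL}. Write $z$ for the class of $\tp$ in $\Lambda/p=\F[[z]]$.

Put $\oo=\OO_C^\flat$. Sending $q$ to $[(\zeta_p,\zeta_{p^2},\dots)]$ gives a map of prisms $\Lambda\to A_{\inf}=W(\oo)$. It is equivariant for the cyclotomic character, and $\oo/z=\OO_C/p$. We fix rational powers of $z$ in $\oo$.

An $\oo$-module is \emph{almost zero} if every $z^\epsilon$ with $\epsilon>0$ kills it. A tower $(P_m)$ is \emph{negligible} if for all $m$ and $\epsilon>0$, some transition map $P_{m'}\to P_m$ is killed by $z^\epsilon$. Negligible towers form a Serre class, and their $\lim$ and $\lim^1$ are almost zero. A map of derived $z$-complete complexes is an almost isomorphism if it is one modulo $z$. Lastly, a map has an \emph{inverse up to $x$} if there is a map in the other direction such that both composites are multiplication by $x$.

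\subsection{Prismatic cohomology}

The disc $\mathcal M$ is the union of the closed polydiscs $\BB_m=\{|u_i|\le|p|^{1/m}\}$. These are $G$-stable, since the maximal ideal of $A$ is. Put $B_m=\OO^+(\BB_m)$ and
$$A^\nu=C(G^\nu,A),\qquad B_m^\nu=C(G^\nu,B_m).$$
As $\nu$ varies, these are the cosimplicial rings of continuous cochains, and there are maps $A^\bullet\to B_m^\bullet$.

Let $Q$ be either $A^\nu$ over the prism $\Lambda$, or $B_m^\nu$ over $A_{\inf}$. Then $Q$ is $p$-torsion-free, and $Q/p$ is $C(G^\nu,\F)[[u_i]]$ or $C(G^\nu,\OO_C/p)[u_i/p^{1/m}]$. The $d$ variables form a $p$-basis over the base. So $Q$ is quasisyntomic and $p$-Cartier smooth, and its module $\Omega^1_Q$ of $p$-complete differentials is free of rank $d$. Its relative prismatic cohomology $\Delta_Q$ has the following natural properties.

\begin{itemize}
\item[(P1)] $H^i(\Delta_Q/I)\cong\Omega_Q^i\{-i\}$, where $\{1\}$ denotes the twist by $I/I^2$ (the Hodge-Tate comparison \cite{BS}, \cite[\S4]{BL}).
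\item[(P2)] Frobenius induces an equivalence $\varphi^*\Delta_Q\simeq L\eta_I\Delta_Q$ \cite[Theorem C]{Bou}. Since $\Delta_Q/I$ lies in degrees $[0,d]$, it follows that $\varphi^*\Delta_Q\to\Delta_Q$ has a natural $\varphi^*\Delta_Q$-linear inverse up to $\tp^{\,d}$.
\end{itemize}

For $Q=B_m^\nu$, let $X=G^\nu\times\BB_m$ be the generic fibre. Evaluation on the prisms attached to affinoid perfectoids over $X$ gives a map $\Delta_Q/p\to R\Gamma(X,\Ofl)$. It factors through the completed perfection of the source. The following fact is well known.

\begin{lem}\label{perf}
The map $\Delta_{Q,\mathrm{perf}}/p\to R\Gamma(X,\Ofl)$ is an almost isomorphism.
\end{lem}

\begin{proof}
Modulo $z$, the source is $Q_{\mathrm{perfd}}/p$, and $Q_{\mathrm{perfd}}$ is the arc-cohomology of the structure sheaf \cite[Corollary 8.11]{BS}. Extracting all $p$-power roots of the $1+u_i$ gives an affinoid perfectoid $\Z_p^d$-torsor $\tilde X\to X$. The ring $\OO^+(\tilde X)$ is the completion of an integral extension $Q'$ of $Q$, and $Q\to Q'$ is an arc-cover.

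The $i$-th term of its \v Cech nerve maps to the ring of locally constant functions $(\Z_p^d)^i\to Q'$. This map is integral and becomes an isomorphism after inverting $p$. It is therefore an almost isomorphism on perfectoidisations \cite[Corollary 8.12]{BS}. So modulo $z$, both sides are almost $R\Gamma(\Z_p^d,\OO^+(\tilde X)/p)$.
\end{proof}

\section{Drinfeld space}\label{drinfeld}

We show that $Y$ satisfies the primitive comparison theorem, as though it were proper.

\subsection{Disc bundles}

For $0\le e\le d$ and $c\ge0$, let
$$\mathbb E_c=\{[y_0:\dots:y_e:w_1:\dots:w_{d-e}]\ :\ |w_i|\le|p|^c\max_j|y_j|\}\subset\PP^d.$$
This is a bundle of polydiscs over $\PP^e$. The zero section splits the cohomology of $\PP^e$ off that of $\mathbb E_c$. Write $\tilde H^s$ for the complement.

\begin{lem}\label{disc}
As $c$ varies, the restriction maps satisfy the following. For every $\epsilon>0$ and all large $c$, the map $\tilde H^s(\mathbb E_0,\OO^+/p)\to\tilde H^s(\mathbb E_c,\OO^+/p)$ is killed by $z^\epsilon$. For all large $c$, the map $\tilde H^s(\mathbb E_0,\F_p)\to\tilde H^s(\mathbb E_c,\F_p)$ is zero.
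\end{lem}

\begin{proof}
Scaling identifies the pairs $(\mathbb E_a,\mathbb E_{a+c})$ for all $a$, so we may compose such estimates. By the Leray spectral sequence, it suffices to prove the first claim for $X\times p^c\BB^f\subset X\times\BB^f$, uniformly in the affinoid perfectoid $X$. Here $\BB^f$ is the unit polydisc of dimension $f=d-e$.

For $c\ge1$, the inclusion factors through $X\times\mathbb T$, where $\mathbb T=\{|T_i|=1\}$ and $T_i=1+w_i$. The $\OO^+/p$-cohomology of $X\times\mathbb T$ is almost
$$\bigoplus_{a\in\Z[1/p]^f}H^*(\Z_p^f,(\OO^+(X)/p)\,T^a).$$
Fix $j$. The summands with $a\notin p^{-j}\Z^f$ are killed by $\zeta_{p^{j+1}}-1$. On the others $p^j\Z_p^f$ acts trivially, so their classes of positive degree restrict to zero on $p^{j+1}\Z_p^f$.

For large $c$, the series $T_i^{1/p^{j+1}}$ converge on $p^c\BB^f$ and are congruent to $1$ modulo $p$. The classes of positive degree therefore die on $X\times p^c\BB^f$, and those of degree zero become pullbacks from $X$. Thus the map on reduced cohomology is almost killed by $\zeta_{p^{j+1}}-1$. Taking $j$ large proves the first claim. By d\'evissage, it also holds for each $\Ofl/z^N$.

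For integers $a\ge0$ and $b\ge1$, the sheaf $\F_p$ is resolved by the two-term complex
$$\mathcal Q_{a,b}=\big[\,z^{-a}\Ofl/z^b\Ofl\xrightarrow{\ \varphi-1\ }z^{-pa}\Ofl/z^b\Ofl\,\big].$$
On each term, the natural map $\mathcal Q_{a,b+1}\to\mathcal Q_{a+1,b}$ factors through multiplication by $z$. So on each term it induces zero on reduced cohomology after increasing $c$. The composite $\mathcal Q_{0,3}\to\mathcal Q_{1,2}\to\mathcal Q_{2,1}$ therefore induces zero on reduced hypercohomology after increasing $c$. This composite represents the identity of $\F_p$.
\end{proof}

\subsection{A primitive comparison theorem}

For a quasi-compact rigid space $U$, let $\mathcal C(U)$ be the cone of
$$R\Gamma(U,\F_p)\otimes\OO_C/p\to R\Gamma(U,\OO^+/p).$$
The complex $\mathcal C(\PP^e)$ is almost zero \cite[Theorem 5.1]{Sch}. Lemma \ref{disc} then shows that, given $\epsilon$, there is a $c$ with this property:
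\begin{itemize}
\item[$(*)$] For all $e$ and $s$, the map $H^s\mathcal C(\mathbb E_0)\to H^s\mathcal C(\mathbb E_c)$ is killed by $z^\epsilon$, and the map $H^s(\mathbb E_0,\F_p)\to H^s(\mathbb E_c,\F_p)$ has finite image.
\end{itemize}
Only finitely many $s$ matter here, since the spaces have \'etale cohomological dimension at most $2d$.

For a primitive $\Z_p$-linear form $\lambda$, put $D_\lambda(m)=\{x\in\PP^d:|\lambda(x)|\ge|p|^m\|x\|\}$. This depends only on the class of $\lambda$ in the finite set $\mathcal H_m=\PP^d(\Z/p^{m+1})$. The $\Gamma$-stable affinoids $U_m=\bigcap_\lambda D_\lambda(m)$ exhaust $\HH$.

\begin{lem}\label{tower}
For each $s$, the tower $H^s\mathcal C(U_m)$ is negligible, and the tower $H^s(U_m,\F_p)$ is pro-isomorphic to a tower of finite groups.
\end{lem}

\begin{proof}
For a set $J$ of forms, put $D_J(m)=\bigcup_{\lambda\in J}D_\lambda(m)$. For any sheaf $\mathcal F$ there is a Mayer-Vietoris spectral sequence
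$$E_1^{-i,s}=\bigoplus_{J\subset\mathcal H_m,\ |J|=i+1}H^s(D_J(m),\mathcal F)\ \Longrightarrow\ H^{s-i}(U_m,\mathcal F).$$
It comes from resolving the extension by zero of $\Z_{U_m}$ by the extensions by zero from the $D_J(m)$. The stalk of this resolution at $x$ is the complex of alternating cochains of the simplex on $\mathcal H_m$, relative to the face $\{\lambda:x\notin D_\lambda(m)\}$. The spectral sequence is natural in $m$, and there is a corresponding one for $\mathcal C$.

Since $s\le2d$, a bounded number of terms contributes to each total degree. Both assertions concern Serre classes of towers, so it suffices to prove them on $E_1$. By $(*)$, it is enough to show that each inclusion $D_J(m)\subset D_J(m+nc)$ factors through a copy of $\mathbb E_c\subset\mathbb E_0$.

Choose integral coordinates in which the $\Z_p$-span of $J$ is generated by the forms $p^{e_i}x_i$, with $0=e_0\le\dots\le e_d\le\infty$. Then
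$$D_J(a)=\{\max_i|p^{e_i}x_i|\ge|p|^a\|x\|\}.$$
One of the $n$ intervals $(a,a+c]$, for $a=m,m+c,\dots,m+dc$, contains no $e_i$. Fix that $a$, and let $e$ be the last index with $e_e\le a$. Use the coordinates $p^{e_i}x_i$ for $i\le e$ and $p^{a+c}x_i$ for $i>e$. In these coordinates $D_J(a+c)=\mathbb E_0$ and $D_J(a)=\mathbb E_c$.
\end{proof}

\begin{prop}\label{primitive}
Suppose $p>n$. Let $\sigma$ be a finite $\F_p$-representation of $\Gamma$, and let $\LL$ be the local system $\sigma(b)$ on $Y$, for some $b\in\Z$.
\begin{enumerate}
\item The group $V^s=H^s(Y,\LL)$ is finite. It has a $\Gal$-stable filtration with graded pieces $H^{s-i}(\Gamma,\mathrm{Sp}_i^*\otimes\sigma)(b-i)$, for $0\le i\le d$.
\item The map $V^s\otimes\oo\to H^s(Y,\LL\otimes\Ofl)$ is an almost isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Since $U_m$ is affinoid, the cohomology of $[U_m/\Gamma]$ with coefficients in $\LL$ or $\LL\otimes\OO^+/p$ has a Hochschild-Serre spectral sequence with discrete coefficient modules. By Lemma \ref{tower}, the spectral sequences for $\LL$ are pro-isomorphic to towers of finite groups, so we may take their limit. By (\ref{CDN}), this gives
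$$H^a(\Gamma,\mathrm{Sp}_i^*\otimes\sigma)(b-i)\Longrightarrow V^{a+i}.$$
The groups on the left are finite, because $\mathrm{Sp}_i^*$ is finitely generated over $\F_p[[\Gamma]]$. The characters $\F_p(-i)$ are distinct for $0\le i\le d<p-1$, so the differentials vanish. This proves (1).

It also shows that the tower $H^s([U_m/\Gamma],\LL)$ is pro-isomorphic to the constant tower $V^s$. By Lemma \ref{tower}, the cones of the comparison maps for the $[U_m/\Gamma]$ have negligible cohomology. Taking the limit, we find that $R\Gamma(Y,\LL)\otimes\oo\to R\Gamma(Y,\LL\otimes\Ofl)$ is an almost isomorphism modulo $z$. Both sides are $z$-complete, so (2) follows.
\end{proof}

\section{Prismatic cohomology of the Lubin-Tate stack}

\subsection{Coefficients}

Let $\V$ be the contravariant prismatic Dieudonn\'e crystal of $\mathcal G$ on the absolute prismatic site of $A^\nu$. It is a vector bundle of rank $n$, compatible with the cosimplicial structure. Writing a bar for reduction modulo $I$, we use three standard facts about it \cite{ALB,Mon,DLMS}.
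\begin{itemize}
\item The Frobenius $\varphi^*\V\to\V$ is injective, with cokernel an invertible $\bar\OO$-module.
\item There is a natural Hodge-Tate sequence $0\to\Lie\mathcal G^D\otimes\bar\OO\to\bar\V\to\omega\otimes\bar\OO\{-1\}\to0$.
\item The \'etale realisation of $\V$ is the linear dual of the Tate module of $\mathcal G$.
\end{itemize}
The Breuil-Kisin twist $(\det\V)\{1\}$ thus has invertible Frobenius. Fix $r,b\ge0$ with
$$h:=r+d\le p-2,$$
and put $\E=\Sym^r\V\otimes((\det\V)\{1\})^{\otimes b}$. Its Frobenius has an inverse up to $I^r$. The crystal $\bar\E$ has a finite filtration with graded pieces $F_a\otimes\bar\OO\{-a\}$ for $0\le a\le r$, where
$$F_a=\Sym^{r-a}(\Lie\mathcal G^D)\otimes\omega^a\otimes(\omega\otimes\det\Lie\mathcal G^D)^{\otimes b}.$$
The mod $p$ \'etale realisation of $\E$ is $\LL=\sigma(b)$, where $\sigma=\Sym^r(\F_p^n)\otimes\det^b$. We keep the notation $V^s=H^s(Y,\LL)$.

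Write $\Delta_Q(\E)$ for the cohomology of $\E$ on the relative prismatic site of $Q$, and put $M_Q=\Delta_Q(\E)/p$.

\begin{lem}\label{local}
The following hold naturally in $Q$.
\begin{enumerate}
\item $M_Q/z$ has a finite filtration with graded pieces $(F_a\otimes_A\Omega_Q^i/p)\{-a-i\}[-i]$, for $0\le a\le r$ and $0\le i\le d$.
\item The Frobenius $\varphi^*M_Q\to M_Q$ has an inverse up to $z^h$.
\item For $Q=B_m^\nu$, there is a map $M_Q\to R\Gamma(G^\nu\times\BB_m,\LL\otimes\Ofl)$, compatible with $\varphi$ and $\Gal$. The cohomology of its cone is killed by a power of $z$ independent of $m$ and $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the filtration of $\bar\E$ and (P1).

For (2), put $D=\Delta_Q/p$, and factor Frobenius as
$$\varphi^*M_Q\to\varphi^*M_Q\,\hat\otimes_{\varphi^*D}\,D\to\Delta_Q(\varphi^*\E)/p\to M_Q.$$
The first map has an inverse up to $z^d$ by (P2), and the last has one up to $z^r$. The middle map is an equivalence. Indeed, modulo $z^p$ both of its sides are filtered with graded pieces $F_a\otimes_AD/z^p$, where $A$ acts through $\varphi:D/z\to D/z^p$.

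For (3), let $\E^{\flat+}$ be the locally free $\Ofl$-module obtained by evaluating $\E/p$ on perfectoid prisms. With $X=G^\nu\times\BB_m$, consider
$$M_Q\to M_Q\,\hat\otimes_D\,D_{\mathrm{perf}}\to R\Gamma(X,\E^{\flat+})\to R\Gamma(X,\LL\otimes\Ofl).$$
The algebra $D_{\mathrm{perf}}$ is the completed colimit of the $D$-module maps $(\varphi^{1-i})^*D\to(\varphi^{-i})^*D$ for $i\ge1$. The $i$-th of these has an inverse up to $z^{d/p^i}$. So $z^{2d/(p-1)}$ kills the cohomology of the cone of the first map. The second map is an almost isomorphism: reduce modulo $z$, filter $\bar\E$, and apply Lemma \ref{perf}.

To define and bound the third map, note that $\E^{\flat+}[1/z]=\LL\otimes\OO^\flat$. Locally, let $Z$ be the matrix expressing a basis of $\E^{\flat+}$ in a basis of $\LL$. Then $\varphi(Z)=PZ$, where $P$ and $z^rP^{-1}$ are integral. At every point we therefore have $|Z|^p\le|Z|$ and $|Z^{-1}|^p\le|z|^{-r}|Z^{-1}|$. Since $r<p-1$, this gives $z\LL\otimes\Ofl\subset\E^{\flat+}\subset\LL\otimes\Ofl$.
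\end{proof}

\subsection{Freeness}

Define
$$T=\Tot M_{A^\bullet},\qquad T'=R\varprojlim_m\Tot M_{B_m^\bullet}.$$
These are derived $z$-complete complexes over $\F[[z]]$ and $\oo$, respectively. There is a natural map $T\otimes_{\F[[z]]}\oo\to T'$, compatible with $\varphi$ and $\Gal$. On both complexes, Frobenius has an inverse up to $z^h$.

\begin{lem}\label{product}
For each $s$ there is a set $J_s$, an isomorphism $\F^{J_s}\cong H^s(T/z)$, and a compatible almost isomorphism $(\oo/z)^{J_s}\to H^s(T'/z)$.
\end{lem}

\begin{proof}
For an $\F$-vector space $V$, put $A_V^\nu=\varprojlim_NC(G^\nu,V\otimes\bar A/\m^N)$ and
$$\Phi(V)=\Tot\big(M_{A^\bullet}/z\otimes_{A^\bullet/p}A_V^\bullet\big).$$
Thus $\Phi(\F)=T/z$. By Lemma \ref{local}(1), each $M_{A^\nu}/z$ is a perfect complex over $A^\nu/p$. Hence $\Phi(V)=R\varprojlim_N(\Phi_N\otimes V)$, where $\Phi_N$ is defined by using $C(G^\bullet,\bar A/\m^N)$ in place of $A^\bullet_V$.

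The complex $\Phi_N$ is built from finitely many cochain complexes of finite-dimensional $G$-modules, so each $H^s\Phi_N$ is finite-dimensional. It follows that $H^s\Phi(V)=\varprojlim_N(H^s\Phi_N\otimes V)\cong V^{J_s}$, for a set $J_s$ independent of $V$.

The $u_i$ are nilpotent in $B_m/p$, so there is a natural map $\Phi(\OO_C/p)\to T'/z$. We check that it is an almost isomorphism on graded pieces, in each cosimplicial degree. Put $L=C(G^\nu,\OO_C)$. On the piece indexed by $(a,i)$, the map is a finite sum of copies of
$$\prod_{\alpha\in\mathbb N^d}L/p\ \longrightarrow\ R\varprojlim_m\bigoplus_{\alpha\in\mathbb N^d}\big(p^{-(|\alpha|+i)/m}L\big)/p.$$
Each transition map kills all but finitely many summands, so we may replace the sum by a product. For fixed $\alpha$, the module $p^{-(|\alpha|+i)/m}L/L$ is killed by $p^{(|\alpha|+i)/m}$, and this exponent tends to zero. So the map is an almost isomorphism on each factor, and hence on the product.
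\end{proof}

\begin{prop}\label{free}
Each $N^s:=H^s(T)$ is a finite free $\F[[z]]$-module. There is an isomorphism $N^s\otimes C^\flat\cong V^s\otimes C^\flat$ compatible with $\varphi$ and $\Gal$.
\end{prop}

\begin{proof}
Totalise the maps of Lemma \ref{local}(3) and take the limit over $m$. This gives $T'\to R\Gamma(Y,\LL\otimes\Ofl)$. Each cohomology group of its cone is killed by a power of $z$, since only finitely many cosimplicial degrees contribute to it. By Proposition \ref{primitive},
$$H^s(T')[1/z]\cong V^s\otimes C^\flat,$$
and the torsion submodule $\tau^s\subset H^s(T')$ is killed by a power of $z$. Put $L^s=H^s(T')/\tau^s$.

Let $a$ be the infimum of the exponents $\epsilon$ with $z^\epsilon\tau^s=0$. The corresponding infimum for $\varphi^*\tau^s$ is $pa$. The kernel of $\varphi^*\tau^s\to\tau^s$ is killed by $z^h$, so $pa\le a+h$. Thus $a\le h/(p-1)<1$. Fix $0<\epsilon<1$ with $z^\epsilon\tau^s=0$ for all $s$.

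We show by induction that $\tau^s$ is almost zero; this is clear for $s<0$. If it holds for $s$, then Lemma \ref{product} gives a short exact sequence of almost modules
$$0\to L^s/z\to(\oo/z)^{J_s}\to\tau^{s+1}\to0.$$
For an $\oo/z$-module $P$, consider the two-periodic complex
$$\cdots\to P\xrightarrow{z^\epsilon}P\xrightarrow{z^{1-\epsilon}}P\to\cdots.$$
It is exact for the first two terms of the sequence, as these are reductions of torsion-free modules. So it is almost exact for $\tau^{s+1}$. Since $z^\epsilon$ kills $\tau^{s+1}$, the element $z^{1-\epsilon}$ acts on it almost surjectively. It also acts nilpotently, so $\tau^{s+1}$ is almost zero.

Consequently $(\oo/z)^{J_s}$ is almost isomorphic to $L^s/z$. As $\oo$ is a valuation ring, every finitely generated submodule of $L^s/z$ is generated by $\dim V^s$ elements. This forces $J_s$ to be finite.

By completeness, each $N^s$ is now finitely generated, and $T\otimes\oo$ is $z$-complete. Lemma \ref{product} shows that $T\otimes\oo\to T'$ is an almost isomorphism. The torsion of $N^s\otimes\oo$ is therefore almost zero, which implies that $N^s$ is free. Inverting $z$ gives the last claim.
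\end{proof}

\subsection{Weights}

Let $\gamma$ be the automorphism $q\mapsto q^{1+p}$ of $\Lambda$. It is trivial on $\Lambda/I=W$, so it acts semilinearly on $T$. It acts on $I/I^2$ by its derivative at $q=\zeta_p$, which is $1+p$. It is also trivial modulo $\tp-p$, the kernel of $q\mapsto1$. So $\gamma(\tp)-\tp$ is divisible by $\tp(\tp-p)$, and
\begin{equation}\label{gammaz}
\gamma(z)/z\equiv1-z\pmod{z^2}.
\end{equation}

\begin{lem}\label{sen}
The operator $\theta=(\gamma-1)/z$ is defined on $N^s$, and induces an endomorphism of $N^s/z=H^s(T/z)$. Its generalised eigenspaces for the eigenvalues $0$ and $h$ are $H^s(G,F_0/p)$ and $H^{s-d}(G,F_r\otimes\Omega^d/p)$, respectively.
\end{lem}

\begin{proof}
Let $\mathcal F$ be $\E$, $\bar\E$, or a subquotient in the filtration of $\bar\E$. Base change along the map of prisms $(\Lambda,\tp)\to(W,p)$ identifies $\Delta_{A^\nu}(\mathcal F)/(\tp-p)$ with the cohomology of $\mathcal F$ on the prismatic site of $A^\nu/p$ over $W$. One checks this on Hodge-Tate graded pieces. The map of prisms is $\gamma$-invariant, so $\gamma-1$ is canonically null modulo $\tp-p$. We obtain a $W$-linear endomorphism $\theta$ of $\Delta_{A^\nu}(\mathcal F)$, natural in $\mathcal F$ and $\nu$, with $\gamma-1=(\tp-p)\theta$.

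By naturality, $\theta$ acts on the Hodge-Tate filtration. The module $F_a\otimes\Omega^i_{A^\nu}\{-a-i\}$ is $p$-torsion-free. On it, $\gamma$ acts by $(1+p)^{-a-i}$ and $\tp-p$ acts by $-p$. So $\theta$ acts by a scalar congruent to $a+i$ modulo $p$.

Now reduce modulo $p$ and totalise. The complex $T/z$ is filtered with graded pieces $R\Gamma(G,F_a\otimes\Omega^i/p)[-i]$, on which $\theta$ acts by $a+i$. The integers $0,\dots,h$ are distinct modulo $p$. The value $0$ occurs only for $(a,i)=(0,0)$, and the value $h$ only for $(a,i)=(r,d)$. The lemma follows, since $N^s/z=H^s(T/z)$ by Proposition \ref{free}.
\end{proof}

\begin{thm}\label{compare}
The dimensions of $H^s(G,F_0/p)$ and $H^{s-d}(G,F_r\otimes\Omega^d/p)$ are the multiplicities in $V^s$ of the characters $\F_p$ and $\F_p(-h)$, respectively. If $\E=\OO$, then Frobenius is bijective on $H^s(G,\bar A)$.
\end{thm}

\begin{proof}
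Put $N=N^s$. Let $\Pi\subset\Gal$ be the preimage of $\mu_{p-1}$ under the cyclotomic character. By the theory of the field of norms, $\Pi$ is the absolute Galois group of $\F((z))$. Proposition \ref{free} says that $N[1/z]$ corresponds to $V^s|_\Pi$ under Fontaine's equivalence between \'etale $\varphi$-modules and Galois representations \cite{Fon}.

By Proposition \ref{primitive}, $V^s$ has a $\Gal$-stable filtration whose quotients are powers of $\F_p(1)$. It corresponds to a filtration of $N[1/z]$ stable under $\varphi$ and $\gamma$. Intersecting with $N$ gives a filtration of $N$ with free quotients of rank one. Both $\theta$ and the inverse of $\varphi$ up to $z^h$ preserve this saturated filtration.

Consider one of the quotients. Since $\F$ is algebraically closed, it has a generator $e$ with $\varphi(e)=z^we$, where $0\le w\le h$. Choose a uniformiser $y$ of $\F((q-1))$ with $y^{p-1}=z$. Then $y^{-w}e$ is fixed by $\varphi$, so the associated character of $\Pi$ is $\F_p(-w)$. This character determines $w$, because $h\le p-2$.

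Write $\gamma(e)=fe$, so that $f\equiv1\pmod z$. As $\gamma$ commutes with $\varphi$, we have $f^{p-1}=(\gamma(z)/z)^w$. By (\ref{gammaz}), $f\equiv1+wz\pmod{z^2}$, that is, $\theta e\equiv we\pmod z$. Hence the multiplicity of the eigenvalue $w$ on $N/z$ equals the multiplicity of $\F_p(-w)$ in $V^s$. Lemma \ref{sen} gives the first assertion.

For the second, the identity $\gamma\varphi=\varphi\gamma$ gives $\theta\varphi=z^{p-1}\varphi\theta$. So on $N/z$, the image of $\varphi$ lies in the generalised $0$-eigenspace of $\theta$. The rank of a high power of $\varphi$ on $N/z$ is the number of quotients with $w=0$, and this is the dimension of that eigenspace. Therefore $\varphi$ is bijective on the eigenspace. When $\E=\OO$, the eigenspace is identified with $H^s(G,\bar A)$ by the structure maps $A^\nu/p\to\Delta_{A^\nu}/(p,I)$. These maps commute with Frobenius.
\end{proof}

\section{Cohomology of the stabiliser group}

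\subsection{Weight zero}

\begin{proof}[Proof of Theorem \ref{vanish}]
Take $r=b=0$, which is allowed since $d\le p-2$. By Proposition \ref{primitive} and Theorem \ref{compare}, $H^s(G,\bar A)$ has the same finite dimension as $H^s(\Gamma,\F_p)$, and Frobenius acts on it bijectively.

The splitting $\bar A=\F\oplus\m$ respects $G$ and Frobenius. The summand $H^s(G,\m)=\varprojlim H^s(G,\m/\m^N)$ is finite-dimensional, so it injects into some $H^s(G,\m/\m^N)$. Frobenius is nilpotent on the latter. Being both bijective and nilpotent on $H^s(G,\m)$, it forces
\begin{equation}\label{m}
H^*(G,\m)=0.
\end{equation}
As in section \ref{LT}, the maximal ideal of $E_0/p$ then has no $\G_n$-cohomology. This ideal is the reduction modulo $p$ of the $p$-complete torsion-free module $(E_0/W(\F_{p^n}))(\chi)$. Hence that module has no cohomology either.
\end{proof}

\subsection{Weight $p-1$}

Assume $p>n+1$, and take $r=p-1-n$ and $b=1$. Then $h=p-2$ and $\sigma=\Sym^r(\F_p^n)\otimes\det$.

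\begin{prop}\label{gl}
There is an isomorphism $H^s(\Gamma,\sigma)\cong H^{s-d}(\Z_p^\times\times\GL_d(\Z_p),\F_p)$.
\end{prop}

\begin{proof}
Let $P_i=\{g\in\Gamma:g_{ij}=0\text{ for }j\ne i\}$, and put $P=P_1$. We first show that restriction $H^*(\Gamma,\sigma)\to H^*(P,\sigma)$ is an isomorphism.

Let $\mathcal I=\mu_{p-1}^n\ltimes\mathcal I_1$ be the Iwahori subgroup, with $\mathcal I_1$ pro-$p$. Its index in $\Gamma$ is prime to $p$. It is thus enough to show that the cokernel of $\sigma\to\sigma\otimes C(\Gamma/P,\F_p)$ has no $\mathcal I$-cohomology. The group $\mathcal I$ has $n$ open orbits on the space $\Gamma/P$ of hyperplanes, with stabilisers $\mathcal I\cap P_i$. Filter $\sigma$ by characters of the torus and apply Shapiro's lemma. It remains to prove that
\begin{equation}\label{res}
H^*(\mathcal I,\lambda)\to\bigoplus_iH^*(\mathcal I\cap P_i,\lambda)
\end{equation}
is an isomorphism for each weight $\lambda$ of $\sigma$.

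Since $p>n+1$, the group $\mathcal I_1$ has a saturated $p$-valuation. Its graded mod $p$ Lie algebra $\mathfrak g$ has a basis $E_{ij}$ of torus weights $\varepsilon_i-\varepsilon_j$. There is a natural spectral sequence $H^*(\mathfrak g,\F_p)\Rightarrow H^*(\mathcal I_1,\F_p)$; see \cite{Laz,Sor} and \cite{DLH}. The same holds for $\mathcal I_1\cap P_i$, whose Lie algebra $\mathfrak p_i$ omits precisely the $E_{ij}$ with $j\ne i$. We compare the $\mu_{p-1}^n$-invariants of the Chevalley-Eilenberg complexes.

The coordinates of $\lambda$ lie in $[1,p-n]$ and sum to $p-1$. A monomial in $\bigwedge\mathfrak g^*$ has a weight $\mu$ with coordinates in $[-d,d]$ and sum zero. The coordinates of $\lambda+\mu$ therefore lie in $[1-d,p-1]$. If all are divisible by $p-1$, then $\lambda+\mu=(p-1)\varepsilon_i$ for some $i$. This forces $\mu_i=d$, so the monomial contains every $E_{ji}^*$ and no $E_{ij}^*$ with $j\ne i$. Such a monomial is nonzero on $\mathfrak p_i$ and zero on every other $\mathfrak p_j$. Hence
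$$\big({\textstyle\bigwedge}\mathfrak g^*\otimes\lambda\big)^{\mu_{p-1}^n}\to\bigoplus_i\big({\textstyle\bigwedge}\mathfrak p_i^*\otimes\lambda\big)^{\mu_{p-1}^n}$$
is an isomorphism of complexes, and (\ref{res}) is an isomorphism.

Now write $P=L\ltimes U$, with $L=\Z_p^\times\times\GL_d(\Z_p)$ and $U\cong\Z_p^d$. Filter $\sigma$ by degree in the first basis vector. The group $U$ acts trivially on the graded pieces $\sigma_a$, which we index by their first weight coordinate $a\in[1,p-n]$. The central subgroup $\mu_{p-1}\subset\Z_p^\times$ of $L$ acts on $H^j(U,\sigma_a)$ with exponent $a+j\in[1,p-1]$. So only the term with $a=p-n$ and $j=d$ contributes to the cohomology of $P$. This term is one-dimensional, and $(t,g)\in L$ acts on it by
$$t^{p-n}\det(g)\cdot t^d\det(g)^{-1}=1.$$
Thus $H^s(P,\sigma)\cong H^{s-d}(L,\F_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weight}]
By (\ref{KS}),
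$$F_r\otimes\Omega^d\cong\omega^{r+1}\otimes\det\Lie\mathcal G^D\otimes\omega^d\otimes(\det\Lie\mathcal G^D)^{-1}=\omega^{p-1}.$$
The character $\F_p(-h)$ equals $\F_p(1)$. In Proposition \ref{primitive} it occurs only for $i=0$. So Theorem \ref{compare} gives $\dim H^s(G,\omega^{p-1}/p)=\dim H^{s+d}(\Gamma,\sigma)$, and Proposition \ref{gl} gives the isomorphism.

For $p>m+1$, Dotto-Le Hung \cite[Theorem 1.1]{DLH} show that $H^*(\GL_m(\Z_p),\F_p)$ is exterior on generators of degrees $1,3,\dots,2m-1$. Taking $m=1$ and $m=d$ gives the dimension.
\end{proof}

\section{Powers of the determinant sphere}\label{top}

\subsection{The cyclic summand}

We recall the construction of \cite{W}. The homotopy fixed points $R_n$ of Morava $E$-theory for the kernel of the determinant carry an action of $\Z_p^\times$. Let $g$ be a topological generator, acting by $\psi^g$. For $\lambda=g^{-\ell(p-1)}$, there is a fibre sequence
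$$X:=\Sdet^{\otimes-\ell(p-1)}\to R_n\xrightarrow{\ \psi^g-\lambda\ }R_n.$$
On Morava modules, it induces the short exact sequence
$$0\to E_*(\chi)\to C(\Z_p^\times,E_*)\to C(\Z_p^\times,E_*)\to0,$$
where $\chi=\det^{\pm\ell(p-1)}$. The sign depends on conventions and plays no role. We have $[\Sdet^{\otimes\ell(p-1)},S^j]=\pi_{-j}X$, and there is a descent spectral sequence \cite{DH}
$$\mathsf E_2^{s,t}=H^s(\G_n,E_t(\chi))\Longrightarrow\pi_{t-s}X.$$
Let $\partial:\pi_0R_n\to\pi_{-1}X$ be the boundary map.

\begin{prop}\label{summand}
For any $n\ge2$ and any odd $p$, the class $\partial(1)$ generates a direct summand $\Z/p^{k+1}$ of $\pi_{-1}X$. This summand injects into $\mathsf E_2^{1,0}$.
\end{prop}

\begin{proof}
The class is killed by $(\psi^g-\lambda)(1)=1-\lambda$, which has valuation $k+1$. It is detected in $\mathsf E_2^{1,0}$ by the algebraic boundary of $1$.

The inclusion $W\subset A$ has a continuous additive $G$-equivariant retraction \cite[Proposition 2.5.1]{BSSW}. This gives a map $\pi_{-1}X\to\mathsf E_2^{1,0}\to H^1(G,W(\chi))$. The target is torsion, since the centre of $G$ acts nontrivially. It therefore equals $H^0(G,W(\chi)\otimes\Q_p/\Z_p)\cong W/p^{k+1}$.

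The image of $\partial(1)$ is the boundary of $1$ for the sequence above with coefficients in $W$. On $G$-invariants, $\psi^g-\lambda$ is multiplication by $1-\lambda$ on $W$, so this image has order $p^{k+1}$. An element of that order generates a summand of $W/p^{k+1}$.
\end{proof}

\subsection{The descent spectral sequence}

In the next proposition we allow $\ell=0$.

\begin{prop}\label{rows}
Suppose $p>n+1$.
\begin{enumerate}
\item $\mathsf E_2^{s,t}=0$ unless $s\le n^2$ and $2p-2$ divides $t$.
\item $\mathsf E_2^{s,0}$ is $(\Z/p^{k+1})^{b_{s-1}}$ if $\ell\ne0$, and $\Z_p^{b_s+b_{s-1}}$ if $\ell=0$.
\item $\mathsf E_2^{s,2p-2}$ is finite, with exactly $c_{s-1}$ cyclic summands. In particular, it vanishes for $s>(n-1)^2+1$.
\item $\mathsf E_2^{s,2-2p}=0$ for $s\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from the action of the central subgroup $\mu_{p-1}$, and from the fact that $G$ has $p$-cohomological dimension $n^2$.

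For (2), Theorem \ref{vanish} and Galois descent identify $\mathsf E_2^{s,0}$, as an abstract group, with $H^s(G,\Z_p(\chi))$. By Theorem \ref{vanish} and \cite{DLH}, the mod $p$ Betti numbers of $G$ are $b_s+b_{s-1}$. These equal its rational Betti numbers \cite{Laz}, so $H^*(G,\Z_p)$ is torsion-free.

Since $p\nmid n$, we have $G=G'\times(1+p\Z_p)$, where the second factor is central and $G'=\det^{-1}(\mu_{p-1})$. Thus $H^s(G',\Z_p)$ is free of rank $b_s$. The character $\chi$ is trivial on $G'$. For $\ell\ne0$, the cohomology of $1+p\Z_p$ with coefficients in $\Z_p(\chi)$ is $\Z/p^{k+1}$, concentrated in degree one. The K\"unneth formula gives (2).

The centre acts on $E_{\pm(2p-2)}(\chi)$ through $a\mapsto a^{(p-1)(\pm1\pm n\ell)}$. This character is nontrivial, as $n\ge2$. So the groups in (3) and (4) are killed by a power of $p$, and they vanish for $s=0$.

By Theorem \ref{weight}, the groups in (3) are finite. Their numbers $\rho_s$ of cyclic summands satisfy $\rho_s+\rho_{s+1}=c_s+c_{s-1}$ and $\rho_0=0$. Hence $\rho_s=c_{s-1}$.

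Finally, multiplication by $v_1$ embeds $\omega^{1-p}/p$ in $\m$. By (\ref{m}), $H^0(\G_n,E_{2-2p}/p)=0$. So $\mathsf E_2^{1,2-2p}$ is torsion-free, and is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $(n-1)^2<2p-2$. Then $n^2\le2(n-1)^2+2\le4p-4$. Let $1\le j\le2p-1$. By Proposition \ref{rows}, the only possibly nonzero group with $t-s=-j$ is $\mathsf E_2^{j,0}$. A differential leaving it lands either in $\mathsf E^{j+2p-1,2p-2}=0$, or in filtration greater than $n^2$. A differential hitting it must start from $\mathsf E^{0,2-2p}=0$. This proves (1).

Now assume only that $n^2\le4p-4$. The groups with $t-s=-1$ are $\mathsf E_2^{1,0}=\Z/p^{k+1}$ and $Q=\mathsf E_2^{2p-1,2p-2}$. The first survives and splits off, by Proposition \ref{summand}. The second could be hit only from $\mathsf E^{0,0}=0$, and its differentials land in filtration greater than $n^2$. So $\pi_{-1}X\cong\Z/p^{k+1}\oplus Q$, and $Q$ has $c_{2p-2}$ cyclic summands.

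By induction on $n$, every integer in $[0,(n-1)^2]$ other than $2$ and $(n-1)^2-2$ is the sum of a subset of $\{1,3,\dots,2n-3\}$. Neither exception equals $2p-2$, since $2p$ is not a square. So $c_{2p-2}>0$ exactly when $2p-2\le(n-1)^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pic}]
The proof of Theorem \ref{main}(1) applies with $\ell=0$, and gives the homotopy groups. If $Z\in\kappa_n$, its descent spectral sequence has the same $\mathsf E_2$-page as that of $S$. By Proposition \ref{rows}, $\mathsf E_2^{s,s-1}=0$ for all $s\ge2$. So $1\in\mathsf E_2^{0,0}$ survives to a map $S\to Z$. This map is an isomorphism on Morava modules, and hence an equivalence.
\end{proof}

\subsection{Beyond the bound}

We use the following case of \cite[Theorem 1.1(b)]{O2}. For $p>n+1$ there are classes $y_i\in\pi_{1-2i}S$ whose products $y_J$, for $J\subset\{1,\dots,n-1\}$, form a basis of $L_{K(1)}S$ as a module over the $K(1)$-local sphere.

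\begin{proof}[Proof of Theorem \ref{iff}]
By Theorem \ref{main}, we may assume $(n-1)^2\ge2p-2$. Since $c_{2p-2}>0$, we can choose $J$ such that $y_J$ has degree $2-2p$.

Let $\zeta\in\pi_{-1}S$ be the class $\partial(1)$ for $\ell=0$. It generates $\mathsf E_2^{1,0}=\Z_p$, and the classes of higher filtration in $\pi_{-1}S$ are torsion. So $y_1$ is a nonzero multiple of $\zeta$, modulo torsion. The group $\pi_{-1}$ of the $K(1)$-local sphere is torsion-free. Hence, in the basis above, the coefficient of $y_\emptyset$ in $\zeta$ is zero. Since $y_i^2=0$, the coefficient of $y_J$ in $y_J\zeta$ is also zero.

As $\lambda\equiv1\pmod p$, the defining fibre sequences give an equivalence $S/p\simeq X/p$. The image $e$ of the unit generates $\pi_*(X/p)$ freely over $\pi_*(S/p)$. Its Bockstein is $\beta e=c\,\zeta e$, where $c=\pm(1-\lambda)/p$. The Bockstein is a derivation and $\beta v_1=\alpha_1$, so
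$$\beta(y_Jv_1e)=(\alpha_1y_J\pm c\,v_1y_J\zeta)\,e.$$
After $K(1)$-localisation, the coefficient of $y_J$ in the bracket is $\alpha_1\ne0$. Therefore the integral Bockstein $x\in\pi_{-1}X$ of $y_Jv_1e$ is nonzero.

Now $x$ is the product of $y_J$ with a class of odd degree. Both factors have positive filtration, so $x$ maps to zero in $\mathsf E_2^{1,0}$. It thus lies outside the summand of Proposition \ref{summand}, and $\pi_{-1}X$ is strictly larger than $\Z/p^{k+1}$.
\end{proof}

\section{Questions}

We have not settled the vanishing conjecture for $p\le n$. The hypothesis $h\le p-2$ enters twice: it makes the torsion exponent in Proposition \ref{free} smaller than one, and it lets a Galois character determine a weight in Theorem \ref{compare}. A counterexample, if there is one, should come from the failure of one of these two steps.

For $p>n+1$ and $n^2>4p-4$, we show that the higher image of $J$ has a nonzero complement, but we do not compute it. That would require the rows $E_{2i(p-1)}$ with $i\ge2$, which lie outside the Fontaine-Laffaille range. Does each of these rows also vanish above degree $(n-1)^2+1$?

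Lastly, when $p\le n+1$ we prove only that $\Z/p^{k+1}$ is a summand. The stabiliser group may then have $p$-torsion, and it would be interesting to know how its finite subgroups contribute to the complement.

\end{document}
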